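\documentclass[12pt,leqno]{article}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\Sh}{Sh}

\begin{document}

\title{Simple torsion groups that coarsely embed into hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}
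\maketitle

\begin{abstract}
We construct infinite finitely generated simple torsion groups that coarsely embed into $\HH^4$ and regularly map to $\HH^3$. Thus the Tits alternative fails for groups that coarsely embed into hyperbolic groups, and a question of Tessera has a negative answer. More generally, every non-elementary hyperbolic group has continuum many quasi-isometry classes of infinite simple torsion quotients that coarsely embed into some $\HH^n$.
\end{abstract}

\section{The results}

A subgroup of a hyperbolic group is virtually cyclic or contains a non-abelian free group. When inclusions are replaced by coarse embeddings, the first class has to be enlarged: by Assouad's theorem \cite{As}, every group of polynomial growth coarsely embeds into a horosphere of some real hyperbolic space $\HH^n$. Tessera \cite{Te} proved that no other finitely generated amenable group appears, after Hume and Sisto \cite{HS} and Le Coz and Gournay \cite{LG} had treated solvable groups. A coarse Tits alternative would follow if every non-amenable group that coarsely embeds into a hyperbolic group contained a non-abelian free group. In this paper we show that such a group need not contain a single element of infinite order.

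Let $f$ be a Lipschitz map from a connected graph of bounded degree to $\HH^n$. It is \emph{regular} \cite{BST} if the preimages of unit balls have bounded cardinality. It is a \emph{coarse embedding} if for every $R$, the preimages of balls of radius $R$ have bounded diameter. Our main result is the following.

\begin{theorem}\label{thm:main}
There are continuum many pairwise non-quasi-isometric infinite $2$-generated simple torsion groups, each of which coarsely embeds into $\HH^4$ and regularly maps to $\HH^3$.
\end{theorem}

In particular these groups coarsely embed into any cocompact lattice of $\mathrm{Isom}(\HH^4)$, which is a hyperbolic group. At the cost of raising the dimension, the construction can be started from any hyperbolic group.

\begin{theorem}\label{thm:quotients}
For every non-elementary hyperbolic group $H$ there is $n$ such that $H$ has continuum many pairwise non-quasi-isometric infinite simple torsion quotients that coarsely embed into $\HH^n$. In particular, some infinite simple torsion group with property (T) coarsely embeds into a hyperbolic group.
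\end{theorem}

The orders of the elements cannot be bounded, because of the following known fact.

\begin{proposition}
A finitely generated group that satisfies a law and coarsely embeds into $\HH^n$ is virtually nilpotent.
\end{proposition}
\begin{proof}
If the growth is subexponential, the group is amenable and \cite{Te} applies. If it is exponential, the group has linear divergence by \cite{DS}, and this is excluded by \cite[Theorem 1.1 and Proposition 1.2]{HS}.
\end{proof}

Following \cite{Te}, call a finitely generated group RHP if it is hyperbolic relative to subgroups of polynomial growth. Such groups, and hence their finitely generated subgroups, coarsely embed into real hyperbolic spaces \cite{DY}. In a question that arose with Hume and Mackay, Tessera asks whether every finitely generated group that regularly or coarsely maps to $\HH^n$ is commensurable to one of these subgroups. He expected a negative answer. We obtain one, even up to quasi-isometry.

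\begin{corollary}
None of the groups in Theorem \ref{thm:main} is commensurable to a subgroup of an RHP group. All but countably many of them are not quasi-isometric to any finitely generated subgroup of an RHP group.
\end{corollary}
\begin{proof}
An infinite simple group has no proper subgroup of finite index, so it would itself lie in an RHP group. But a torsion subgroup of a relatively hyperbolic group is finite or parabolic, and torsion subgroups of finitely generated virtually nilpotent groups are finite. For the second assertion, RHP groups are finitely presented, so they have only countably many finitely generated subgroups up to isomorphism.
\end{proof}

The groups are obtained in the classical way, by killing large powers one after another \cite{Gr,Ol,De}. Simplicity comes from coprime exponents, in the spirit of \cite{OT}. The difficulty is to control the geometry of the limit at all scales, since the hyperbolicity constants of the successive quotients tend to infinity. Earlier results on such limits, for instance those of Hume and Mackay \cite{HM}, bound the separation profile along a sequence of scales only. We control instead the $\ell^p$-norm of a weight needed to cut the group in a balanced way. This quantity is a relative of the Poincar\'e profiles of \cite{HMT}. We show that killing a large enough power increases it as little as we wish (Proposition \ref{prop:filling}), and that a bound on it, together with a bound on capacities, produces a map to $\HH^n$ (Proposition \ref{prop:maps}).

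Several ideas come from elsewhere. That a long relator costs little in $\ell^p$ for $p>1$ underlies the bounds on conformal dimension of Bourdon and Kleiner \cite{BK} and Mackay \cite{Ma}. The passage from one scale to all scales in Lemma \ref{lem:guard} is inspired by \cite{KL,Ca}. Our linked families are a version of the brambles of \cite{ST}, and Lemma \ref{lem:w} imitates the construction of tree decompositions from balanced separators. Naor and Neiman \cite{NN} used the local lemma to build Assouad embeddings.

We do not know whether the dimensions in Theorem \ref{thm:main} are optimal. Mackay, MacManus and Spriano \cite{MMS} proved that a finitely presented group that regularly maps to $\HH^2$ is virtually a free product of free and surface groups. The $k$-planar conjecture discussed there would extend this to finitely generated groups, and would make $\HH^3$ optimal for regular maps.

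\begin{question}
Does an infinite finitely generated torsion group coarsely embed into $\HH^3$? Does the Tits alternative hold for finitely presented groups that coarsely embed into some $\HH^n$?
\end{question}

\section{An application to small cancellation groups}

Hume and Sisto exhibit $C'(1/6)$ groups with no coarse embedding into a hyperbolic group, and ask which infinitely presented small cancellation groups have one \cite[Question 1.5]{HS}. Our construction puts no constraint on the elements whose powers are killed, so it provides many examples.

\begin{theorem}\label{thm:words}
Let $w_1,w_2,\ldots$ be elements of a non-abelian free group $F$ of finite rank, and let $n_1,n_2,\ldots$ be positive integers. There are $m_i\geq n_i$ such that $F/\ncl{w_1^{m_1},w_2^{m_2},\ldots}$ is infinite, coarsely embeds into $\HH^4$ and regularly maps to $\HH^3$.
\end{theorem}

\begin{corollary}
Some infinitely presented $C'(1/6)$ group coarsely embeds into $\HH^4$.
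\end{corollary}
\begin{proof}
Take $w_i=a^ib^i$ and $n_i=7$. The pieces of $w_i^{m_i}$ have length at most $2i$.
\end{proof}

\section{The proof: two propositions}

We fix a real number $p>1$. Graphs are connected, have bounded degree, and are identified with their vertex sets. A \emph{weight} on a graph is a function $\sigma\geq0$ on its vertices, and its \emph{norm} is $\|\sigma\|_p$. The $\sigma$-length $\sigma(\gamma)$ of a path is the sum of the weights of its vertices, endpoints included. A path may consist of one vertex. Let $d_\sigma(x,y)$ be the infimum of the $\sigma$-lengths of paths from $x$ to $y$. It satisfies the triangle inequality, and $d_\sigma(x,y)\geq\max(\sigma(x),\sigma(y))$, with equality if $x=y$. Put
\[\diam_\sigma A=\sup_{x,y\in A}d_\sigma(x,y),\]
with $\diam_\sigma\emptyset=0$. We say that $\sigma$ \emph{stretches} $A$ if $\diam_\sigma A\geq1$, and that it stretches a family of sets if it stretches each member. A \emph{linked family} is a finite family of non-empty finite sets of vertices, any two of which intersect.

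A graph $\Gamma$ has \emph{cheap cuts} if there are $C$ and $t_1,t_2,\ldots$ such that the following hold in every finite connected subgraph $\Lambda$.
\begin{itemize}
\item[(A)] Every linked family is stretched by a weight of norm at most $C$.
\item[(B)] If $d_\Gamma(x,y)\geq t_j$, then $\{x,y\}$ is stretched by a weight of norm at most $2^{-j}$.
\end{itemize}

\begin{proposition}\label{prop:maps}
A graph with cheap cuts regularly maps to $\HH^{n+1}$ for every integer $n>p$, and coarsely embeds into $\HH^{n+1}$ for every integer $n>2p$.
\end{proposition}

Now let $G$ be a group with a finite generating set $S$, Cayley graph $\Gamma$ and word length $|\cdot|$. Quotients of $G$ are always equipped with the image of $S$. A weight $\sigma$ on $G$ is \emph{decaying} if $e^{c|\cdot|}\sigma\in\ell^p(G)$ for some $c>0$. Its translates are the weights $h\sigma=\sigma(h^{-1}\,\cdot\,)$. We say that $G$ is \emph{$C$-cuttable} if there is a finite set $\Sigma$ of decaying weights of norm less than $C$ such that every linked family in $\Gamma$ is stretched by a translate of a member of $\Sigma$. Finally, let $\capa_G(x)$ be the infimum of the norms of the decaying weights that stretch $\{1,x\}$.

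If $g$ has infinite order in a hyperbolic group, $E(g)$ denotes the maximal virtually cyclic subgroup containing it. Some power of $g$ generates a normal subgroup of $E(g)$. The heart of the paper is the next statement, in which the constant $C$ does not change.

\begin{proposition}\label{prop:filling}
Let $G$ be a $C$-cuttable non-elementary hyperbolic group. Let $g$ be an element of infinite order with $\langle g\rangle$ normal in $E(g)$, and put $G_m=G/\ncl{g^m}$.
\begin{itemize}
\item[(i)] For all large $m$, the group $G_m$ is $C$-cuttable.
\item[(ii)] For every $x\in G$, we have $\limsup_m\capa_{G_m}(x)\leq\capa_G(x)$.
\item[(iii)] For every $\epsilon>0$ there is $t$ such that, for all large $m$, every $x\in G_m$ with $|x|\geq t$ satisfies $\capa_{G_m}(x)<\epsilon$.
\end{itemize}
\end{proposition}

The two propositions are proved in \S\ref{sec:maps} and \S\ref{sec:filling}, independently of each other. The theorems are deduced in \S\ref{sec:groups}.

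\section{From cuts to maps}\label{sec:maps}

In this section $\Gamma$ has cheap cuts and $\Lambda$ is a finite connected subgraph. No constant depends on $\Lambda$. We first strengthen (A).

\begin{lemma}\label{lem:theta}
For every $\theta>0$ there is $C_\theta$ such that, for every finite measure $\mu$ on $\Lambda$, some weight of norm at most $C_\theta$ stretches all sets $A$ with $\mu(A)>\theta\mu(\Lambda)$.
\end{lemma}
\begin{proof}
Assume $\mu(\Lambda)=1$. The case $\theta\geq1$ is empty, so suppose that $\sigma$ works for $2\theta$. Call $A$ bad if $\mu(A)>\theta$ and $\diam_{3\sigma}A<1$. Choose a maximal family of disjoint bad sets $A_1,\ldots,A_N$, so $N<1/\theta$. Let $U_i$ be the union of the bad sets meeting $A_i$. Then $\diam_{3\sigma}U_i<3$, hence $\mu(U_i)\leq2\theta$. So the bad subsets of $U_i$ form a linked family, which is stretched by a weight $\sigma_i$ of norm at most $C$. Every bad set lies in some $U_i$, so $3\sigma+\sum_i\sigma_i$ works for $\theta$.
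\end{proof}

The next lemma provides the height coordinate of our map in the upper half-space model.

\begin{lemma}\label{lem:w}
Let $q>p$. There are constants $L,M,t'_1,t'_2,\ldots$ such that $\Lambda$ carries a positive weight $w$ with the following properties.
\begin{itemize}
\item[(W1)] If $x$ and $y$ are adjacent, then $w(x)\leq Lw(y)$.
\item[(W2)] If $\diam_wA\leq R$, then at most $M(R/r)^q$ vertices of $A$ have weight at least $r$.
\item[(W3)] If $d_\Gamma(x,y)\geq t'_j$, then $d_w(x,y)\geq j\min(w(x),w(y))$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $D$ bound the degrees and put $L=2D$. Write $w^p(A)=\sum_{x\in A}w(x)^p$. Call a positive weight $w$ \emph{good} if it satisfies (W1) and
\[w^p(A)\leq M\max(1,\diam_wA)^q\quad\text{for all }A.\]
We claim that, for suitable $M\geq1$ and $t'_j$, every good $w$ admits a weight $w'$ such that
\begin{itemize}
\item[(a)] $w\leq w'\leq\max(w,1)$, and $2w'$ is good;
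\item[(b)] $d_{w'}(x,y)\geq2j$ whenever $w(x),w(y)\geq1$ and $d_\Gamma(x,y)\geq t'_j$.
\end{itemize}
Let $A^{+r}$ be the set of $x$ with $d_w(x,a)\leq r$ for some $a\in A$. We build two kinds of auxiliary weights.

Put $\theta=2^{-p-1}$, and call a set $A$ overloaded if $\diam_wA<1$ and $w^p(A)>\theta M$. Choose a maximal family of disjoint overloaded sets $A_i$, and let $U_i$ be the union of the overloaded sets meeting $A_i$. Then $\diam_wU_i\leq3$, so $w^p(U_i)\leq3^qM$. By Lemma \ref{lem:theta}, a weight of norm at most $C'=C_{3^{-q}\theta}$ stretches all overloaded subsets of $U_i$. Truncate it at $1$, set it to zero outside $U_i^{+1}$, and call the result $\sigma_i$. Any $w'\geq\max(w,\sigma_i)$ still stretches these sets. Indeed, a path of $w'$-length less than $1$ that starts in $U_i$ stays in $U_i^{+1}$ and meets no truncated value.

Next choose $\epsilon_j>0$ with $\epsilon_j^pM^2(52j^2)^q\leq2^{-j}$. By (B) there is $t'_j$ such that, when $d_\Gamma(x,y)\geq t'_j$, some weight of norm at most $\epsilon_j$ gives length at least $2j$ to every path from $x$ to $y$. Choose such a weight for every $j$ and every pair with $w(x),w(y)\geq1$, $d_w(x,y)<2j$ and $d_\Gamma(x,y)\geq t'_j$. Set it to zero outside $\{x\}^{+2j}$. Any $w'$ that dominates $w$ and these weights satisfies (b).

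Let $\sigma\leq1$ be the maximum of all the weights of both kinds, and define
\[w'(x)=\max\Big(w(x),\ \max_yL^{-d_\Lambda(x,y)}\sigma(y)\Big).\]
This weight satisfies (W1) and (b), lies between $w$ and $\max(w,1)$, and stretches every overloaded set. Suppose that $w'(x)=L^{-d_\Lambda(x,y)}\sigma(y)>w(x)$. By (W1), the vertex at distance $i$ from $y$ on a geodesic to $x$ has $w$-weight less than $L^{-i}$, so $d_w(x,y)\leq2$. Since $\sum_xL^{-p\,d_\Lambda(x,y)}\leq2$, we get for every $A$
\[w'^p(A)\leq w^p(A)+2\sigma^p(A^{+2}).\]
Put $T=\max(1,\diam_wA)$. If the support of $\sigma_i$ meets $A^{+2}$, then $A_i\subset A^{+6}$. As $w$ is good, this happens for at most $(13T)^q/\theta$ indices $i$. Similarly, for each $j$, at most $M(13jT)^q\cdot M(4j)^q$ weights of the second kind have a support meeting $A^{+2}$. Therefore
\[w'^p(A)\leq w^p(A)+C''T^q,\qquad C''=2\big(13^qC'^p/\theta+1\big).\]
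The constant $C''$ does not depend on $M$. Choose $M$ with $C''\leq\min(\theta,2^{q-p}-1)M$. If $\diam_{w'}A\geq1$, then $2^pw'^p(A)\leq M(2\diam_{w'}A)^q$. Otherwise $A$ is not overloaded, and $2^pw'^p(A)\leq2^{p+1}\theta M=M$. So $2w'$ is good, which proves the claim.

Start from the good constant weight $w_0=1/(2|\Lambda|)$, and put $w_{k+1}=2w'_k$. The weights $v_k=2^{-k}w_k$ satisfy $v_k\leq v_{k+1}\leq\max(v_k,2^{-k})$. They are eventually equal to a weight $w\leq1$, which satisfies (W1) and $v_k\leq w\leq\max(v_k,2^{-k})$ for all $k$.

For (W2) we may assume $r\leq\min(R,1)$. Choose $k$ with $2^{-k}<r\leq2^{1-k}$. If $w(x)\geq r$, then $w_k(x)\geq1$. Since $w_k$ is good, $A$ has at most $M(2^kR)^q\leq2^qM(R/r)^q$ such vertices. This is (W2) with $2^qM$ in place of $M$. For (W3), take the first $k$ with $w_k(x),w_k(y)\geq1$. One of these two values is at most $2$, so $\min(w(x),w(y))\leq2^{1-k}$. On the other hand, (b) gives $d_w(x,y)\geq2^{1-k}j$.
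\end{proof}

The horizontal coordinates are made from the following random maps; compare the prioritized embeddings of \cite{EFN}. We use the sup norm on $\R^n$.

\begin{lemma}\label{lem:random}
Given $n$ and $\epsilon,\eta>0$, there is $L_0\geq1$ with the following property. Let $x_1,\ldots,x_N$ be distinct points of a finite metric space $(V,\rho)$. There is a random $1$-Lipschitz map $u:V\to[0,1]^n$ such that each $u(x)$ is uniformly distributed, and $(u(x_i),u(x_j))$ has density at most $1+\eta$ whenever $\rho(x_i,x_j)\geq L_0\max(i,j)^\epsilon$.
\end{lemma}
\begin{proof}
By \cite{Bou,JL}, a metric space with at most $2^l$ points embeds with distortion $O(l)$ into a Euclidean space of dimension $O(l)$. Apply this to the first $2^l$ points, and extend the coordinates to $V$. We obtain $O(l)$ real $1$-Lipschitz functions such that, for $i,j\leq2^l$, one of them differs at $x_i$ and $x_j$ by at least $c\rho(x_i,x_j)/l^2$. Here $c>0$ is a universal constant. Divide these functions by a large constant times $l^3$, and let $l$ vary. This gives finitely many functions $f_\nu$ whose Lipschitz constants add up to at most $1/2$, and such that, for a smaller $c$ and all $i\neq j$,
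\[\max_\nu|f_\nu(x_i)-f_\nu(x_j)|\geq c\,\rho(x_i,x_j)/(\log\max(i,j))^5.\]
Let $\xi$ and the $\xi_\nu$ be independent and uniform in $[0,1]^n$, and put $U=\xi+\sum_\nu f_\nu\xi_\nu$ modulo $\Z^n$. Then $U(x_i)$ is uniform and independent of $U(x_i)-U(x_j)$. If $|f_\nu(x_i)-f_\nu(x_j)|\geq t\geq1$ for some $\nu$, this difference has density at most $(1+1/t)^n$. For $L_0$ large this is at most $1+\eta$. To obtain $u$, apply to each coordinate the measure-preserving map $\R/\Z\to[0,1]$ given by twice the distance to $0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:maps}]
Choose $p<q<s$ and $0<\alpha<1$ with $n\alpha>s$. If $n>2p$, choose them with $n\alpha>2s$. Choose $\epsilon>0$ with $q(1+s\epsilon)<s$; in particular $q\epsilon<1$. Take $w$ from Lemma \ref{lem:w}, rescaled so that $\sum_xw(x)\leq1$. Let $\rho\leq1$ be the metric on $\Lambda$ that equals $d_w$ off the diagonal.

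Two small constants $\lambda,\eta$ and a large constant $W$ will be chosen later, in this order. Let $L_0$ be given by Lemma \ref{lem:random}. Put $b=4^{n+1}$, and assume that $b\lambda^\alpha\leq1$, $\lambda^{\alpha-1}\geq b+1$ and $\eta':=(1+\eta)^{4^n}-1\leq1$. For $k\geq0$ put
\[r_k=\lambda^k,\qquad a_k=r_k^\alpha,\qquad V_k=\{x:w(x)\leq r_k\},\qquad\mu_k(x)=(w(x)/r_k)^s.\]
We say that $x,y\in V_k$ are \emph{separated at stage $k$} if
\[\rho(x,y)\geq L_0r_k\big(W/\min(\mu_k(x),\mu_k(y))\big)^\epsilon.\]
The right side decreases with $k$. For $x,y\in V_k$, let $\omega_k(x,y)=2^J$, where $J$ is the number of stages $0\leq j<k$ at which they are separated.

Few pairs are not separated. Fix $x\in V_k$, and consider the $y$ that are not separated from $x$ at stage $k$, with $w(y)\leq w(x)$ and $2^{-i-1}<w(y)/r_k\leq2^{-i}$. By (W2) there are at most $M(2L_0W^\epsilon2^{(i+1)(1+s\epsilon)})^q$ of them, and each has $\mu_k(y)\leq2^{-is}$. The sum over $i\geq0$ converges by the choice of $\epsilon$. So there is $C_1$, independent of $W$, such that for every $A\subset V_k$ with $\mu_k(A)\leq W$,
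\begin{equation}\label{eq:near}
\sum_{x,y\in A\text{ not separated}}\mu_k(x)\mu_k(y)\leq C_1W^{1+q\epsilon}.
\end{equation}

We construct maps $\phi_k:\Lambda\to\R^n$, starting from $\phi_0=0$. For $z$ in the grid $a_k\Z^n$, let $V_k(z)=\{x\in V_k:|\phi_k(x)-z|\leq ba_k\}$. We require, for all such $z$,
\begin{equation}\label{eq:I}
\mu_k(V_k(z))\leq W.
\end{equation}
If $n>2p$, we require the stronger inequality
\begin{equation}\label{eq:II}
\sum_{x,y\in V_k(z)}\mu_k(x)\mu_k(y)\omega_k(x,y)\leq W^2.
\end{equation}
Both hold for $k=0$.

Suppose that $\phi_k$ is constructed. List $V_k(z)$ by decreasing weight. By \eqref{eq:I}, a vertex $x$ has rank at most $W/\mu_k(x)$. Let $u_z$ be the random map given by Lemma \ref{lem:random} for this list and the metric $\rho/r_k$, chosen independently for each $z$. Let $\chi_z(\xi)=\min(1,\max(0,2-|\xi-z|/a_k))$, and put
\[\phi_{k+1}(x)=\phi_k(x)+a_k\sum_z\chi_z(\phi_k(x))\,u_z(x).\]
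At each point, at most $4^n$ of the $\chi_z$ are non-zero and at least one equals $1$. This has three consequences.
\begin{itemize}
\item We have $|\phi_{k+1}-\phi_k|\leq4^na_k$. Hence $V_{k+1}(z')\subset V_k(z)$ whenever $|z'-z|\leq a_k$.
\item If $\phi_k$ is $(a_k/r_k)$-Lipschitz for $\rho$, then $\phi_{k+1}$ is Lipschitz with constant $(b+1)a_k/r_k\leq a_{k+1}/r_{k+1}$.
\item Each $\phi_{k+1}(x)$ has density at most $a_k^{-n}$. If $x,y$ are separated at stage $k$, the law of $(\phi_{k+1}(x),\phi_{k+1}(y))$ is at most $1+\eta'$ times the product of its marginals.
\end{itemize}
Let $\mathcal E_z$ be the event that the required inequality fails at stage $k+1$ for some $z'\in a_{k+1}\Z^n$ with $|z'-z|\leq a_k$. It depends only on the maps $u_{z''}$ with $|z''-z|\leq(b+2)a_k$, and only finitely many of these events are non-empty. By the Lov\'asz local lemma \cite{AS}, they can all be avoided once their probabilities are below a constant depending only on $n$.

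Consider first \eqref{eq:I}. The variable $Z=\mu_{k+1}(V_{k+1}(z'))$ has mean at most $(2b)^n\lambda^{n\alpha-s}W$, which is at most $W/2$ for small $\lambda$. By the third point above and \eqref{eq:near}, its variance is at most $\lambda^{-2s}(\eta'W^2+C_1W^{1+q\epsilon})$. Chebyshev's inequality and a sum over $z'$ give
\[\mathbb P(\mathcal E_z)\leq4(3\lambda^{-\alpha})^n\lambda^{-2s}\big(\eta'+C_1W^{q\epsilon-1}\big).\]
This is as small as we like for $\eta$ small and then $W$ large.

Now consider \eqref{eq:II}. For all $z'$ at once, its left side at stage $k+1$ is at most the sum of $\mu_{k+1}(x)\mu_{k+1}(y)\omega_{k+1}(x,y)$ over the pairs in $V_k(z)\cap V_{k+1}$ with $|\phi_{k+1}(x)-\phi_{k+1}(y)|\leq2ba_{k+1}$. A pair separated at stage $k$ has $\omega_{k+1}=2\omega_k$, and it occurs in this sum with probability at most $2(4b\lambda^\alpha)^n$. Any other pair has $\omega_{k+1}=1$. Markov's inequality and \eqref{eq:near} give
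\[\mathbb P(\mathcal E_z)\leq4(4b)^n\lambda^{n\alpha-2s}+C_1\lambda^{-2s}W^{q\epsilon-1}.\]
This is small for $\lambda$ small and then $W$ large. The induction is complete.

Let $\phi=\lim\phi_k$, so that $|\phi-\phi_k|\leq2\cdot4^na_k$. If $r_{k+1}<\rho(x,y)\leq r_k$, then $|\phi(x)-\phi(y)|\leq(b+1)a_k\leq(b+1)\lambda^{-\alpha}\rho(x,y)^\alpha$. Together with (W1), this shows that
\[f(x)=(\phi(x),w(x)^\alpha)\in\R^n\times(0,\infty)=\HH^{n+1}\]
sends adjacent vertices to points at bounded distance.

Suppose that $f(Y)$ has diameter at most $R$, and let $x_0\in Y$. All constants below may depend on $R$. The weights of the points of $Y$ are comparable to $w(x_0)$, and $\phi(Y)$ has diameter $O(w(x_0)^\alpha)$. Let $k$ be the last stage at which $r_k$ exceeds a large constant times $w(x_0)$, or $k=0$ if there is none. Then $Y\subset V_k(z)$ for some $z$, and $\mu_k$ is bounded below on $Y$. By \eqref{eq:I}, the cardinality of $Y$ is bounded. If \eqref{eq:II} holds, then $\omega_k<2^J$ on $Y\times Y$ for some constant $J$. So either $k<J$, or no two points of $Y$ are separated at stage $k-J$. In both cases $\rho=O(w(x_0))$ on $Y\times Y$, and (W3) bounds the diameter of $Y$ in $\Gamma$.

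None of these bounds depends on $\Lambda$. Let $\Lambda$ run through the balls about a vertex of $\Gamma$, and compose with isometries so that this vertex has a fixed image. A subsequence converges pointwise to the required map.
\end{proof}

\section{Killing a large power}\label{sec:filling}

We write $(a|b)_y$ for the Gromov product. In a $\delta$-hyperbolic graph, it differs by at most $\delta$ from the distance between $y$ and a geodesic $[a,b]$. We take $\delta\geq1$ large enough for both the thin triangle condition and the four point condition. We begin with a known Helly property (compare \cite{CDV}).

\begin{lemma}\label{lem:helly}
For every linked family $\cF$ in a $\delta$-hyperbolic graph, there is a vertex $y$ such that each member of $\cF$ contains points $a,b$ with $(a|b)_y\leq4\delta$.
\end{lemma}
\begin{proof}
Fix a vertex $o$. Let $A_0\in\cF$ maximize $r(A)=\min_{a,b\in A}(a|b)_o$, and put $r=r(A_0)$. Let $y$ be at distance $\lfloor r\rfloor$ from $o$ on a geodesic to a point of $A_0$. Given $A\in\cF$, pick $a\in A\cap A_0$. Then $y$ is within $\delta$ of the point at distance $\lfloor r\rfloor$ from $o$ on $[o,a]$. As $r(A)\leq r$, some $b\in A$ has $(a|b)_o\leq r+\delta$. So $[a,b]$ passes within $3\delta+1$ of $y$.
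\end{proof}

From now on $G$, $g$ and $G_m$ are as in Proposition \ref{prop:filling}, and $\Gamma_m$ is the Cayley graph of $G_m$. Put $E=E(g)$ and $E_m=E/\langle g^m\rangle$. The group $G$ is hyperbolic relative to $E$ \cite[Theorem 7.11]{Bo2}. Enlarge $S$ to a finite set $S'$ containing generators of $E$, and let $d_P$ be the resulting word metric on a coset $P$ of $E$.

The \emph{cusped space} $X$ of Groves and Manning \cite{GM} is the graph with vertex set $G\times\N$ and the following edges. The level $G=G\times\{0\}$ is the Cayley graph for $S'$. Each $(x,k)$ is joined to $(x,k+1)$. For $k\geq1$, it is also joined to $(x',k)$ if $x,x'$ lie in the same coset $P$ and $0<d_P(x,x')\leq2^k$. The sets $P\times\N$ are the \emph{horoballs}, and $k(y)=k$ is the \emph{depth} of $y=(x,k)$. Define $X_m$ in the same way from $G_m$ and $E_m$. Paths in $X_m$ lift to $X$.

Distances $d$, balls $B(1,R)$ and Gromov products refer to $X$ or $X_m$. Gromov products in $\Gamma$ are written $(a|b)^\Gamma_y$. We use three known facts.
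\begin{itemize}
\item[(F1)] There is $\delta$ such that, for all large $m$, the group $E_m$ embeds in $G_m$ and both $X$ and $X_m$ are $\delta$-hyperbolic. For each $R$ and all large $m$, the projection $X\to X_m$ is an isometry between the balls $B(1,R)$. See \cite{Os,GM,AGM}, and \cite[\S2.3]{GMS} for groups with torsion.
\item[(F2)] For two points in the horoball over $P$, in $X$ or in $X_m$,
\[d\big((x,k),(x',k')\big)=2\log_2\max\big(d_P(x,x'),2^k,2^{k'}\big)-k-k'+O(\delta).\]
In particular, horoballs are uniformly quasiconvex \cite[Lemmas 3.10 and 3.26]{GM}.
\item[(F3)] The inclusion $G\subset X$ extends continuously to the Gromov boundaries \cite{Ge}. By compactness, an upper bound on $(a|b)_1$ for $a,b\in G$ gives an upper bound on $(a|b)^\Gamma_1$.
\end{itemize}
The letter $K$ denotes a constant that may change from line to line. It never depends on $m$, nor on the parameters $R$ and $\ell$ below.

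Let $Y\subset X_m$ be a ball, a geodesic segment or a horoball, and let $\pi$ be a nearest point projection onto $Y$. By quasiconvexity there is $K_1\geq4\delta$, depending only on $\delta$, such that:
\begin{itemize}
\item $d(\pi a,\pi b)\leq d(a,b)+K_1$;
\item $d(a,y)\geq d(a,\pi a)+d(\pi a,y)-K_1$ for all $y\in Y$;
\item $(a|b)_{\pi a}\leq K_1$ whenever $d(\pi a,\pi b)\geq K_1$.
\end{itemize}
Put $K_0=K_1+1$ and $K_2=4K_1+2$. A path in $\Gamma_m$ from $a$ to $b$ \emph{crosses} a vertex $y$ of $X_m$ if $(a|b)_y\leq K_0$.

\begin{lemma}\label{lem:chop}
Let $\gamma$ be a path in $\Gamma_m$ from $a$ to $b$, with a vertex projecting at distance at least $K_1$ from $\pi a$. The sequence of vertices of $\gamma$ can be split into consecutive pieces $\gamma_1,\ldots,\gamma_N$ with the following properties. Let $a_i$ be the first vertex of $\gamma_i$, and put $a_{N+1}=b$. Then $a_{i+1}$ and all vertices of $\gamma_i$ project within $K_2$ of $\pi a_i$. Moreover, some subpath of $\gamma_i$ crosses every vertex within distance $1$ of $\pi a_i$.
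\end{lemma}
\begin{proof}
End $\gamma_i$ at the first vertex that projects at distance at least $K_1$ from $\pi a_i$, and let $a_{i+1}$ be the next vertex. If some vertices are left at the end, add them to the last piece.
\end{proof}

Until the end of the proof of Lemma \ref{lem:guard}, we fix $\ell\in\N\cup\{\infty\}$ and only consider paths in $\Gamma_m$ with at most $\ell$ vertices. This applies also to the definition of $d_\sigma$ and $\diam_\sigma$ on $G_m$. Paths in $\Gamma$ are not restricted.

Call a weight $\tau$ on $G_m$ a \emph{guard} if it gives length at least $1$ to every path whose endpoints satisfy $(a|b)_1\leq K_0+k_0$. The constant $k_0$ is fixed in the next proof. That lemma shows that deep vertices are cheap to guard.

\begin{lemma}\label{lem:deep}
Let $\tau$ be a guard, $y=(x,k)\in X_m$ and $P=xE_m$. Every path crossing $y$ has length at least $1$ for the weight
\[\tau_y=K2^{-k}\max\{z\tau:\ z\in P,\ d_P(x,z)\leq K2^k\}.\]
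Moreover $\|\tau_y\|_p^p\leq K2^{-(p-1)k}\|\tau\|_p^p$.
\end{lemma}
\begin{proof}
The bound on the norm holds because $E$ has linear growth. Let $\gamma$ be a path from $a$ to $b$ that crosses $y$. If $k\leq k_0$, then $(a|b)_x\leq K_0+k_0$, so $\gamma$ has $x\tau$-length at least $1$. It suffices to take $K\geq2^{k_0}$.

Suppose that $k>k_0$. Let $a',b'\in P$ be the projections of $a,b$ to the horoball over $P$. Then $(a'|b')_y\leq K_0+K_1$. By (F2), this means that
\[\max(d_P(a',x),2^k)\cdot\max(d_P(b',x),2^k)\leq K2^k\max(1,d_P(a',b')).\]
For $k_0$ large enough it follows that $d_P(a',b')\geq2^k/K$ and $d(a',b')\geq K_1$. The triangle inequality for $d_P$ also shows that one of $a',b'$, say $a'$, is within $d_P$-distance $K2^k$ of $x$. Apply Lemma \ref{lem:chop}. The points $\pi a_i$ lie in $P$, and by (F2) consecutive ones are at bounded $d_P$-distance. So there are at least $2^k/K$ pieces $\gamma_i$ for which $z=\pi a_i$ is within $d_P$-distance $K2^k$ of $x$. Each of them has $z\tau$-length at least $1$.
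\end{proof}

Fix a maximal set $\cN$ of pairwise non-adjacent vertices of $X$. Since $E$ is quasi-isometric to $\Z$, balls of any given radius contain a bounded number of points of $\cN$. Let $\cN_R$ be the set of $y\in\cN$ with $|d(1,y)-R|\leq K_2+1$. The \emph{shadow} $\Sh(y)$ is the set of $a\in G$ such that some geodesic $[1,a]$ of $X$ passes within $K_2+1$ of $y$. For a weight $\sigma$ on $G$, put
\[\beta_y=\diam_\sigma\Sh(y),\qquad\Theta_R(\sigma)=\sum_{y\in\cN_R}2^{-(p-1)k(y)}\beta_y^p.\]

\begin{lemma}\label{lem:shadow}
If $\sigma$ is decaying, then $\Theta_R(\sigma)$ is finite and tends to $0$ as $R\to\infty$.
\end{lemma}
\begin{proof}
Let $\sigma^+(z)$ be the sum of $\sigma$ over the word ball about $z$ of radius $\max_{h\in S'}|h|$. Choose $c>0$ with $e^{c|\cdot|}\sigma^+\in\ell^p$. We have $d_\sigma(a,b)\leq\sigma^+(\gamma)$ for every $S'$-path $\gamma$ from $a$ to $b$. For $z\in G$, let $T_z\subset X$ be the union of a geodesic $[1,z]$ and the geodesic ray $\{z\}\times\N$.

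Let $a,b\in\Sh(y)$, and let $\lambda$ be a geodesic of $X$ joining them. For $v\in\lambda$ we have $(a|v)_1\geq(a|b)_1\geq d(1,y)-K$, so $[1,v]$ passes within $K$ of $y$. Replace each excursion of $\lambda$ into a horoball, say from $a'$ to $b'$, by a $d_P$-geodesic from $a'$ to $b'$. After erasing loops we get an $S'$-path $\gamma$ from $a$ to $b$.

Every vertex $z$ of $\gamma$ satisfies $d(y,T_z)\leq K$. This is clear if $z\in\lambda$. Otherwise $z$ is on one of the $d_P$-geodesics. By (F2), the point $v=(z,\lceil\log_2d_P(a',b')\rceil)$ has $(a'|b')_v\leq K$, so it is within $K$ of $\lambda$. Then $y$ is within $K$ of $[1,v]$, which lies in the $\delta$-neighbourhood of $T_z$.

By (F3), the points of $\lambda\cap G$ are within word distance $K$ of a geodesic of $\Gamma$ from $a$ to $b$. The $d_P$-geodesics are uniform quasi-geodesics of $\Gamma$, so the same holds for all of $\gamma$. Hence $\gamma$ has at most $K(1+t)$ vertices of word length at most $t$, for every $t$. H\"older's inequality now gives
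\[\beta_y^p\leq K\sum_{z:\ d(y,T_z)\leq K}\big(e^{c|z|}\sigma^+(z)\big)^p.\]
Therefore $\Theta_R(\sigma)\leq K\sum_z(e^{c|z|}\sigma^+(z))^p\psi_R(z)$, where $\psi_R(z)$ is the sum of $2^{-(p-1)k(y)}$ over the $y\in\cN_R$ within $K$ of $T_z$.

In a hyperbolic space, a geodesic meets an annulus of bounded width in at most two sets of bounded diameter. So $\psi_R(z)$ has a bounded number of terms. For fixed $z$, the depths of the corresponding $y$ tend to infinity with $R$. Thus $\psi_R$ is uniformly bounded and tends to $0$ pointwise, and we conclude by dominated convergence.
\end{proof}

We can now move weights from $G$ to $G_m$. For each $a\in G_m$ choose a geodesic $[1,a]$ in $X_m$. Lift it to a path starting at $1\in X$, and let $\tilde a\in G$ be its endpoint. The lift is a geodesic, so $(\tilde a|\tilde b)_1\leq(a|b)_1$. Write $\tilde A=\{\tilde a:a\in A\}$.

Let $R>2K_2+4K_1$ be an integer, and take $m$ so large that the balls $B(1,2R)$ of $X$ and $X_m$ are identified. Given a decaying weight $\sigma$ on $G$ and a guard $\tau$, define a weight on $G_m$ by
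\[\bar\sigma=\sigma\,1_{B(1,R)}+\max_{y\in\cN_R}\beta_y\tau_y.\]
The points of $G\cap B(1,R)$, and the elements $z$ that occur in these $\tau_y$, have word length at most some $R'$ independent of $m$. So for every $c\geq0$,
\begin{equation}\label{eq:norm}
\|e^{c|\cdot|}\bar\sigma\|_p\leq e^{cR'}\Big(\|\sigma\|_p+K\Theta_R(\sigma)^{1/p}\,\|e^{c|\cdot|}\tau\|_p\Big).
\end{equation}

\begin{lemma}\label{lem:transfer}
If a finite set $A\subset G_m$ contains points $a',b'$ with $(a'|b')_1\leq R/2$, then $\diam_{\bar\sigma}A\geq\diam_\sigma\tilde A$.
\end{lemma}
\begin{proof}
Let $Y=B(1,R)$, and let $\pi a$ be the last point of $Y$ on the chosen geodesic $[1,a]$. Call $a$ \emph{inner} if $d(1,\pi a)<R-K_2$, and \emph{outer} otherwise. If $a$ is inner, every vertex of $G_m$ that projects within $K_2$ of $\pi a$ lies in $Y$, and so is identified with its lift. If $a$ is outer, choose $y(a)\in\cN_R$ within distance $1$ of $\pi a$. Then the lift of every vertex that projects within $K_2$ of $\pi a$ lies in $\Sh(y(a))$.

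Let $a,b\in A$. Suppose first that $a$ is inner or that $d(\pi a,\pi b)\geq K_1$. We show that $\bar\sigma(\gamma)\geq d_\sigma(\tilde a,\tilde b)$ for every path $\gamma$ from $a$ to $b$. If Lemma \ref{lem:chop} does not apply, then $a$ is inner and $\gamma$ lies in $Y$, so this is clear. Otherwise split $\gamma$ into pieces. If $a_i$ is outer and $y=y(a_i)$, a subpath of $\gamma_i$ crosses $y$, and Lemma \ref{lem:deep} gives
\[d_\sigma(\tilde a_i,\tilde a_{i+1})\leq\beta_y\leq\beta_y\tau_y(\gamma_i).\]
If $a_i,\ldots,a_j$ is a maximal run of inner points with $j\leq N$, the subpath from $a_i$ to $a_{j+1}$ lies in $Y$. So $d_\sigma(\tilde a_i,\tilde a_{j+1})$ is at most its $\sigma1_Y$-length. Different runs give disjoint subpaths. Adding these inequalities proves the assertion.

Suppose now that $a$ is outer and $d(\pi a,\pi b)<K_1$. Then $d_\sigma(\tilde a,\tilde b)\leq\beta_{y(a)}$. One of $a',b'$ projects at distance at least $K_1$ from $\pi a$, for otherwise
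\[(a'|b')_1\geq(\pi a'|\pi b')_1\geq R-K_2-2K_1>R/2.\]
Every path from $a$ to that point has a subpath crossing $y(a)$. Hence $\diam_{\bar\sigma}A\geq\beta_{y(a)}$.
\end{proof}

Let $\Sigma$ be the finite set of weights which shows that $G$ is $C$-cuttable. They decay exponentially, so a geodesic of $\Gamma$ that stays far from $1$ has length less than $1$ for each of them. Thus there is $t_0$ such that, for $\sigma\in\Sigma$,
\begin{equation}\label{eq:centre}
d_{h\sigma}(a,b)\geq1\ \Longrightarrow\ \text{every geodesic of $\Gamma$ from $a$ to $b$ passes within $t_0$ of $h$.}
\end{equation}

\begin{lemma}\label{lem:guard}
For all large $m$ there is a decaying guard on $G_m$, for $\ell=\infty$, of norm at most $K$.
\end{lemma}
\begin{proof}
We first solve the corresponding problem in $G$. Let $a,b\in G$ satisfy $(a|b)_1\leq K_0+k_0$. By (F3), a geodesic of $\Gamma$ from $a$ to $b$ contains a point $z$ with $|z|\leq K$. The linked family $\{\{a,b\},\{a,z\},\{z,b\}\}$ is stretched by some $h\sigma$ with $\sigma\in\Sigma$. By \eqref{eq:centre}, $h$ is within $t_0$ of both parts of the geodesic, hence within $2t_0$ of $z$. So the decaying weight
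\[\sigma_0=\max\{h\sigma:\sigma\in\Sigma,\ |h|\leq K+2t_0\}\]
stretches every such pair $\{a,b\}$.

By Lemma \ref{lem:shadow}, we can fix $R\geq2(K_0+k_0)$ so large that $K\Theta_R(\sigma_0)^{1/p}\leq1/4$ in \eqref{eq:norm}. Then fix $c>0$ with $e^{cR'}\leq2$. Let $m$ be large and let $\ell$ be finite. A finitely supported guard exists, namely the indicator function of $G_m\cap B(1,\ell+K_0+k_0)$. If $\tau$ is a finitely supported guard, then so is the weight $\bar\sigma_0$ built from it, by Lemma \ref{lem:transfer} applied to pairs. Moreover
\[\|e^{c|\cdot|}\bar\sigma_0\|_p\leq2\|\sigma_0\|_p+\tfrac12\|e^{c|\cdot|}\tau\|_p.\]
By iteration we obtain a guard $\tau$ with $\|e^{c|\cdot|}\tau\|_p\leq5\|\sigma_0\|_p$. Let $\ell\to\infty$ and take a pointwise limit along a subsequence.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:filling}]
From now on $\ell=\infty$, and $\tau$ is the guard of Lemma \ref{lem:guard}. By \eqref{eq:norm} and Lemma \ref{lem:shadow}, for each decaying $\sigma$ the weight $\bar\sigma$ is decaying, and its norm exceeds $\|\sigma\|_p$ by an amount that tends to $0$ as $R\to\infty$, uniformly in $m$.

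(i) By Lemma \ref{lem:deep} there is $k_1$, independent of $m$, such that $\tau_\infty=\sup_{k\geq k_1}\tau_{(1,k)}$ has norm less than $C$. This weight is decaying, since it is at most $K\max_{z\in E_m}z\tau$ and $E_m$ is finite.

Let $\cF$ be a linked family in $G_m$, with union $V$. Enlarge it to a maximal linked family of subsets of $V$. It then contains $B$ or $V\setminus B$, for every $B\subset V$. Apply Lemma \ref{lem:helly} in $X_m$, and translate so that the resulting vertex is $(1,k)$. If $k\geq k_1$, then $\tau_\infty$ stretches $\cF$. Otherwise each member of $\cF$ contains points $a,b$ with $(a|b)_1\leq K_0+k_1$.

In this second case, the sets $\tilde A$ with $A\in\cF$ form a linked family in $G$. It is stretched by some $h\sigma$ with $\sigma\in\Sigma$. We claim that $|h|\leq K$. Let
\[B=\{a\in V:(\tilde a|h)^\Gamma_1>|h|/2\}.\]
If $B\in\cF$, then $B$ contains $a,b$ with $(\tilde a|\tilde b)_1\leq K_0+k_1$, while $(\tilde a|\tilde b)^\Gamma_1\geq|h|/2-K$. So (F3) bounds $|h|$. If $V\setminus B\in\cF$, then all $a,b\in V\setminus B$ satisfy $(\tilde a|1)^\Gamma_h,(\tilde b|1)^\Gamma_h\geq|h|/2$, hence $(\tilde a|\tilde b)^\Gamma_h\geq|h|/2-K$. So \eqref{eq:centre} bounds $|h|$. This proves the claim.

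Only finitely many weights $h\sigma$ can therefore occur, independently of $m$ and $\cF$. Fix $R\geq2(K_0+k_1)$ so large that all the corresponding $\overline{h\sigma}$ have norm less than $C$, and take $m$ large. By Lemma \ref{lem:transfer}, $\overline{h\sigma}$ stretches $\cF$. These weights and $\tau_\infty$ show that $G_m$ is $C$-cuttable.

(ii) Let $\sigma$ be a decaying weight that stretches $\{1,x\}$. If $R\geq d(1,x)$ and $m$ is large, the image of $x$ in $G_m$ lifts to $x$. Since $(1|x)_1=0$, Lemma \ref{lem:transfer} shows that $\bar\sigma$ stretches $\{1,x\}$ in $G_m$. Now let $R\to\infty$.

(iii) Let $r\geq K_1$ be an integer and let $x\in G_m$ satisfy $d(1,x)\geq r$. Let $Y$ be the initial segment of length $r$ of $[1,x]$. By Lemma \ref{lem:chop}, every path from $1$ to $x$ has at least $r/K_2$ disjoint subpaths, each crossing a vertex of $Y$. So the decaying weight $(K_2/r)\max_{y\in Y}\tau_y$ stretches $\{1,x\}$. Its norm is at most $Kr^{1/p-1}$, which is less than $\epsilon$ for a suitable $r$. By (F1), for all large $m$, the points of $G_m\cap B(1,r)$ have word length less than some $t$ independent of $m$.
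\end{proof}

\section{... and the groups}\label{sec:groups}

It remains to start the induction and to choose the elements to be killed.

\begin{lemma}\label{lem:start}
A free group of finite rank, with a free basis, is $2$-cuttable for every $p>1$. Every hyperbolic group is $C$-cuttable for some $p$ and $C$.
\end{lemma}
\begin{proof}
In a tree, the subtrees spanned by the members of a linked family have a common vertex. The indicator function of that vertex stretches the family. In a hyperbolic group, for $\epsilon>0$ small, every path from $a$ to $b$ has $e^{-\epsilon|\cdot|}$-length at least a constant times $e^{-\epsilon(a|b)^\Gamma_1}$. This is the chain inequality used to construct visual metrics \cite[III.H.3.21]{BH}. By Lemma \ref{lem:helly}, we can take $\Sigma$ to consist of a large multiple of $e^{-\epsilon|\cdot|}$. This weight is decaying when $p$ is large.
\end{proof}

\begin{lemma}\label{lem:radical}
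In Proposition \ref{prop:filling}, the group $G_m$ is non-elementary hyperbolic for large $m$. If $G$ has no non-trivial finite normal subgroup, then neither does $G_m$ for large $m$.
\end{lemma}
\begin{proof}
The first assertion is classical \cite{Gr,Ol,De}. A finite normal subgroup $N$ of $G_m$ moves some vertex $y$ of $X_m$ by at most $K$. By normality the same holds for the translates of $y$, and so, with a larger $K$, for the points of geodesics between them. A geodesic between two different horoballs meets $G_m$. By normality again, $N\subset B(1,K)$. For large $m$, (F1) shows that $N$ lifts to a finite normal subgroup of $G$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main}, \ref{thm:quotients} and \ref{thm:words}]
For Theorems \ref{thm:main} and \ref{thm:words}, let $H_0$ be the free group (of rank $2$ in the first case), and fix $1<p<3/2$. For Theorem \ref{thm:quotients}, let $H_0$ be the quotient of $H$ by its maximal finite normal subgroup, and take $p$ from Lemma \ref{lem:start}. In all cases $H_0$ is $C$-cuttable for some $C$.

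We construct quotients $H_0\to H_1\to\cdots$ and numbers $t_1,t_2,\ldots$ such that each $H_i$ is non-elementary hyperbolic, has no non-trivial finite normal subgroup, is $C$-cuttable, and satisfies
\begin{equation}\label{eq:cap}
\capa_{H_i}(x)<2^{-j}\quad\text{whenever }1\leq j\leq i\text{ and }|x|\geq t_j.
\end{equation}
A \emph{step} consists in choosing an element $g\in H_i$ of infinite order with $\langle g\rangle$ normal in $E(g)$, and putting $H_{i+1}=H_i/\ncl{g^m}$. For any such $g$, all large $m$ are allowed. Indeed, define $t_{i+1}$ by Proposition \ref{prop:filling}(iii) with $\epsilon=2^{-i-1}$. This gives \eqref{eq:cap} for $H_{i+1}$ when $|x|\geq t_{i+1}$. The finitely many shorter elements lift to elements of the same length, to which part (ii) applies. The other properties follow from part (i) and Lemma \ref{lem:radical}.

Let $H_\infty$ be the direct limit of an infinite sequence of steps. It is infinite, since a finite limit would be finitely presented and so equal to some $H_i$. Each finite subgraph of its Cayley graph lifts to $H_i$ for all large $i$, with the same word distances. Restricting weights to this subgraph gives (A) and (B). So $H_\infty$ has cheap cuts. By Proposition \ref{prop:maps}, it coarsely embeds into $\HH^{n+1}$ for $n>2p$ and regularly maps to $\HH^{n+1}$ for $n>p$. When $p<3/2$, this gives $\HH^4$ and $\HH^3$ respectively.

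For Theorem \ref{thm:words}, treat the $w_i$ in order. If $w_i$ has finite order in the current group, let $m_i$ be a large multiple of that order. Otherwise make a step with $g$ a power of $w_i$. If only finitely many steps occur, the last group $G$ still has cheap cuts: (B) follows from Proposition \ref{prop:filling}(iii) for any $g$, because each finite subgraph of its Cayley graph survives in $G_m$ for large $m$.

For the other two theorems, we carry out countably many tasks, each of which remains accomplished in further quotients. The first kind of task is to give a prescribed element $h$ finite order. This takes at most one step, with $g$ a power of $h$.

The second kind is, given $h$ and a generator $x$, to ensure that $h=1$ or $x\in\ncl h$. Suppose that $h\neq1$ in the current group. Then $N=\ncl h$ is non-elementary and normalizes no non-trivial finite subgroup, because the largest such subgroup would be normal. By \cite[Lemma 3.8]{Ol}, $N$ contains an element $u$ of infinite order with $E(u)=\langle u\rangle$. Choose $x'\in xN$ outside $E(u)$. By \cite[Lemma 4.3]{Mi}, for large $r$ the element $g=x'u^r\in xN$ has infinite order and $E(g)=\langle g\rangle$. Make a step with this $g$ and an exponent $m$. If $h$ is still non-trivial, repeat the procedure with an exponent $m'$ prime to $m$. Modulo $\ncl h$ we then have $x^m=x^{m'}=1$, so $x\in\ncl h$. When all tasks are done, $H_\infty$ is an infinite simple torsion group. It inherits property (T) if $H$ has it, as is the case for cocompact lattices in $\mathrm{Sp}(2,1)$.

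Finally we vary the quasi-isometry class. The \emph{spectrum} of a finitely generated group is the set of lengths of those relations that do not follow from shorter ones. It is finite for a hyperbolic group. Bowditch \cite{Bo1} showed that, for two quasi-isometric groups, every large element of one spectrum is within a bounded factor of an element of the other.

After each task, let the construction branch in two, by making one extra step along each branch. Number all the steps of the resulting tree, each after its predecessors. Before step $k$, choose $L_k\geq\max(k,L_{k-1})$ bounding the spectra of all groups constructed so far. By (F1), we can take the exponent at step $k$ so large that the shortest non-trivial element of the kernel has length $\ell_k>kL_k$. Then $\ell_k$ lies in the spectrum of the new group, so $\ell_k\leq L_{k+1}$. Later steps create no new relation of length at most $(k+1)L_{k+1}$. Hence $\ell_k$ lies in the spectrum of every limit group whose branch uses step $k$. The spectrum of any other limit group avoids the interval $(L_k,(k+1)L_{k+1}]$, which contains $[\ell_k/k,k\ell_k]$. Given two distinct branches, infinitely many steps are used by one and not by the other. So their limits are not quasi-isometric.
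\end{proof}

\begin{remark}
The groups of Theorem \ref{thm:main} can be chosen with separation profile $O(v^a)$, for any prescribed $a>0$. Indeed, in a connected subgraph with $v$ vertices, the sets of more than $v/2$ vertices form a linked family. By (A) it is stretched by a weight with sum at most $Cv^{1-1/p}$. By the region growing lemma of \cite{LR}, one can delete $O(v^{1-1/p}\log v)$ edges so that no component with at least two vertices is stretched. It remains to take $p$ close to $1$. For an amenable group, such a bound with $a<1$ forces polynomial growth \cite{Te}. So amenability cannot be replaced there by the absence of non-abelian free subgroups.
\end{remark}

\end{document}
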